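\documentclass[11pt,a4paper]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\providecommand{\A}{\mathbf A}
\providecommand{\CC}{\mathbf C}
\providecommand{\Q}{\mathbf Q}
\providecommand{\Z}{\mathbf Z}
\providecommand{\LL}{\mathbf L}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathscr O}
\providecommand{\Sym}{\mathrm S}
\providecommand{\SB}{\mathrm{SB}}
\providecommand{\Var}{\mathrm{Var}}
\providecommand{\Vol}{\operatorname{Vol}}
\providecommand{\cdim}{\operatorname{cdim}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{chapter}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
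\numberwithin{equation}{chapter}

\title{Symmetric Powers of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a very general complex complete intersection of dimension $n\ge 70$ with an equation of degree at least $4$, or of dimension $n\ge 8$ with an equation of degree at least $5$.
We prove that the $k$th symmetric power of $X$ is not stably birational to any product of varieties of dimension less than $kn$, and that the symmetric powers of $X$ are algebraically independent in the Grothendieck ring of varieties.
In particular, the motivic zeta function of $X$ is irrational, however large its Fano index may be.
The first two statements fail for cubic hypersurfaces.
The proof degenerates $X$ to a bundle of incompressible quadrics over a Calabi--Yau manifold.
\end{abstract}

\setcounter{tocdepth}{1}
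\tableofcontents

\chapter*{Introduction}

Two varieties $V$ and $W$ over an algebraically closed field are \emph{stably birational} if $V\times\P^a$ and $W\times\P^b$ are birational for some $a$ and $b$.
Stable birational classes form a commutative monoid $\SB$ under products, and its unit is the class of \emph{stably rational} varieties.
The \emph{$k$th symmetric power} of a quasi-projective variety $V$ is the quotient $\Sym^kV$ of $V^k$ by the symmetric group.
We call a complete intersection in $\P^N_\CC$ \emph{very general} if it is defined by equations whose coefficients are algebraically independent over $\Q$.

A stably rational variety is one that can be reduced to a point.
This paper is about a broader question: can a complete intersection, or one of its symmetric powers, be built from varieties of smaller dimension at all?

In low degree the answer can be positive.
Symmetric powers of rational varieties are rational \cite{Mattuck}.
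Two general points of a smooth cubic hypersurface $X$ determine a third, which shows that $\Sym^2X$ is stably birational to $X$.
Galkin and Shinder \cite{GS} turned this observation into a relation in the Grothendieck ring $K_0(\Var_\CC)$.
Over nonclosed fields, Koll\'ar \cite{Kollar2018} showed that the symmetric powers of a Severi--Brauer variety fall into finitely many stable birational classes.

Negative answers for symmetric powers have come from differential forms.
Larsen and Lunts \cite{LL2003} constructed an isomorphism
\begin{equation*}
K_0(\Var_\CC)/(\LL)\cong\Z[\SB],\qquad \LL:=[\A^1],
\end{equation*}
which sends a smooth projective variety to its stable birational class.
They used it to study Kapranov's zeta function $\zeta_V(T)=\sum_k[\Sym^kV]\,T^k$, and found that for a surface it is rational exactly when the Kodaira dimension is negative \cite{LL2004}.
Their obstructions are holomorphic forms and plurigenera, and these vanish on Fano varieties.

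For Fano complete intersections, attention has centered on the variety itself.
Koll\'ar \cite{Kollar1995} proved by reduction modulo $2$ that a very general hypersurface in $\P^N_\CC$ is not ruled once its degree exceeds roughly $\frac23N$; see \cite{Fiammengo} for a refinement.
Braune \cite{Braune} obtained the same conclusion for multi-degrees $(d_1,\dots,d_c)$ with $\sum d_i\ge\frac23N+c+1$, by performing Mori's degeneration \cite{Mori} on all the equations at once.
Totaro \cite{Totaro2016} proved stable irrationality in a range similar to Koll\'ar's, and Schreieder \cite{Schreieder} in a logarithmic range.
Very recently the degree was made independent of the dimension.
Hotchkiss \cite{Hotchkiss} proved that very general hypersurfaces of degree at least $5$ are not stably rational, B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} did the same for quartics, and Liang and Xu \cite{LX} extended these results to complete intersections.

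We show that, with the degree still independent of the dimension, neither $X$ nor any of its symmetric powers can be decomposed.
Call a complete intersection of dimension $n$ and multi-degree $(d_1,\dots,d_c)$ \emph{admissible} if
\begin{equation*}
\max_i d_i\ge4\ \text{ and }\ n\ge70,\qquad\text{or}\qquad \max_i d_i\ge5\ \text{ and }\ n\ge8.
\end{equation*}

\begin{theorem}[=Theorem \ref{Main}]
\label{IntroThm1}
Let $X$ be a very general admissible complete intersection of dimension $n$.
Let $k_1,\dots,k_m$ be positive integers, and let $Y_1,\dots,Y_r$ be complex varieties.
Suppose that
\begin{equation*}
\Sym^{k_1}X\times\dots\times\Sym^{k_m}X
\qquad\text{and}\qquad
Y_1\times\dots\times Y_r
\end{equation*}
are stably birational.
Then $\{1,\dots,m\}$ is a disjoint union of possibly empty subsets $I_1,\dots,I_r$ such that $\dim Y_j\ge n\sum_{i\in I_j}k_i$ for all $j$.
\end{theorem}

The simplest case, $m=r=k_1=1$, says that $X$ is not stably birational to a variety of smaller dimension. This contains both stable irrationality and nonruledness.
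Our subject is what happens beyond that case.

\begin{corollary}
\label{IntroCor}
Let $X$ be a very general admissible complete intersection of dimension $n$.
\begin{enumerate}
\item For $k\ge1$, the class $[\Sym^kX]$ does not lie in the subring of $K_0(\Var_\CC)/(\LL)$ generated by the varieties of dimension less than $kn$.
\item The classes $[X],[\Sym^2X],[\Sym^3X],\dots$ are algebraically independent over $\Z$ in $K_0(\Var_\CC)/(\LL)$, and hence in $K_0(\Var_\CC)$.
\item The zeta function $\zeta_X$ is not rational. More precisely, its image under some homomorphism from $K_0(\Var_\CC)$ to a field is not rational.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\sigma_k\in\SB$ be the stable birational class of $\Sym^kX$.
By resolution of singularities, the image $s_k$ of $[\Sym^kX]$ in $\Z[\SB]$ is $\sigma_k$ plus a combination of classes of varieties of dimension less than $kn$.
The subring in (1) is spanned by the classes of products of such varieties.
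By Theorem \ref{IntroThm1} with $m=1$, none of these classes is $\sigma_k$. This gives (1).

For a partition $\lambda=(k_1,\dots,k_m)$, put $|\lambda|=\sum k_i$, $\sigma_\lambda=\prod\sigma_{k_i}$ and $s_\lambda=\prod s_{k_i}$.
If $\sigma_\lambda=\sigma_\mu$, then Theorem \ref{IntroThm1}, applied in both directions, shows that $|\lambda|=|\mu|$ and that each of $\lambda,\mu$ refines the other. So $\lambda=\mu$.

Now let $\sum c_\mu s_\mu$ be a nonconstant polynomial in the $s_k$, and choose $\lambda$ with $c_\lambda\ne0$ and $|\lambda|$ maximal.
Each term in the expansion of $s_\mu$ is the class of a product of dimension at most $n|\mu|$, and only the leading term $\sigma_\mu$ attains this bound.
By Theorem \ref{IntroThm1}, a product in the class $\sigma_\lambda$ has dimension at least $n|\lambda|$.
Hence $\sigma_\lambda$ has coefficient $c_\lambda$ in $\sum c_\mu s_\mu$. This gives (2).

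By (2), the nonzero polynomials in the $[\Sym^kX]$ form a multiplicative subset of $K_0(\Var_\CC)$ not containing $0$, so some prime ideal avoids it.
In the residue field of that prime, the nonconstant coefficients of $\zeta_X$ are algebraically independent over $\Q$.
The coefficients of a rational power series lie in a finitely generated field, so (3) follows.
\end{proof}

For hypersurfaces, the degree bound $4$ is optimal in Theorem \ref{IntroThm1} and in parts (1) and (2) of the corollary, as quadrics and cubics show.
The bounds $70$ and $8$ on the dimension come from our examples, and we do not expect them to be optimal.

Different complete intersections are also independent of one another.

\begin{theorem}[=Theorem \ref{Free}]
\label{IntroThm2}
Let $X_1,\dots,X_s$ be admissible Fano complete intersections, of any dimensions and multi-degrees, whose coefficients are jointly algebraically independent over $\Q$.
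Then the classes of the varieties $\Sym^kX_a$, for $k\ge1$ and $1\le a\le s$, freely generate a commutative submonoid of $\SB$.
\end{theorem}

To prove these theorems we choose a hypersurface $\{F=0\}$ that is double along a Calabi--Yau manifold $B$, and consider the family $F=t^2G$.
Dividing the equations of $B$ by $t$, as in the degenerations of Mori and Braune, brings out a new component $E$ of the special fiber. It is a quadric bundle over $B$.
We arrange that its generic fiber is \emph{incompressible}, meaning that all of its rational self-maps are dominant.
The holomorphic forms on $\Sym^kB$ then control the ways in which the base of $\Sym^kE$ can be factored, and theorems of Karpenko and Merkurjev prevent the fiber from being made smaller.

We pass from $E$ to $X$ by the motivic volume of Nicaise and Shinder \cite{NS}.
As in the work of Nicaise and Ottem \cite{NO}, one has to rule out cancellation in the volume.
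Here a comparison of dimensions does this, so we need no explicit resolution and no information about the rest of the special fiber.

Several ingredients are borrowed.
Quadric bundles with monomial coefficients are the reference varieties of \cite{Schreieder}.
Producing them from singular hypersurfaces of bounded degree is the idea of \cite{Hotchkiss} and \cite{BBPZ}.
In particular, the products of $2\times2$ minors in Proposition \ref{quartics}, and their triangular structure, are adapted from \cite{BBPZ}.
The first Witt index was used to study ruledness of quadrics by Totaro \cite{Totaro2007}, and forms on symmetric powers are the tool of \cite{LL2003}.
What differs from \cite{BBPZ} is that our base is not uniruled, and that incompressibility takes the place of unramified cohomology.

We do not settle the stable rationality problem for any new multi-degree.
In particular, our construction gives nothing for complete intersections of quadrics and cubics.

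Chapter 1 studies the bundle $E$ and its symmetric powers.
Chapter 2 constructs the degenerations, and Chapter 3 combines the two.
All fields have characteristic zero.

\chapter{Incompressible quadric bundles}

\section{Canonical dimension}

Let $F$ be a field.
Let $V$ and $W$ be smooth, projective, geometrically integral varieties over $F$.

\begin{definition}
The \textbf{canonical dimension} $\cdim V$ is the least dimension of the image of a rational map $V\dashrightarrow V$.
We call $V$ \textbf{incompressible} if $\cdim V=\dim V$.
We call $V$ and $W$ \textbf{equivalent} if there are rational maps $V\dashrightarrow W$ and $W\dashrightarrow V$, not necessarily dominant.
\end{definition}

Canonical dimension cannot increase when $F$ is extended.
Varieties that are stably birational over $F$ are equivalent.
The next lemma is well known.

\begin{lemma}
\label{equivalent}
If $V$ and $W$ are equivalent, then $\cdim V=\cdim W$.
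\end{lemma}

\begin{proof}
We use the Lang--Nishimura lemma: if $V$ has a point over an extension of $F$, then so does every proper variety that receives a rational map from $V$.
Let $Z\subseteq V$ be the closure of the image of a rational self-map.
Then $V$ has an $F(Z)$-point, so $W$ has one.
This point is a dominant rational map from $Z$ to a closed subvariety $Z'\subseteq W$.
Thus $V$ maps rationally to $Z'$.
As $V$ has an $F(W)$-point, so does $Z'$.
Hence $\cdim W\le\dim Z'\le\dim Z$, and the lemma follows by symmetry.
\end{proof}

Now let $W$ be a complex variety.
There is a dominant rational map $W\dashrightarrow R(W)$ to a smooth projective variety that is not uniruled, whose geometric generic fiber is birational to a smooth rationally connected variety.
This is the \textbf{maximal rationally connected fibration}, and it is birationally unique; see \cite[Section IV.5]{Kollar1996} and \cite{GHS}.
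By uniqueness it is compatible with products.
Let $W_\eta$ be a smooth projective model of its generic fiber over $\CC(R(W))$.

\begin{definition}
The \textbf{reduced dimension} of $W$ is
\begin{equation*}
\rho(W):=\dim R(W)+\cdim W_\eta.
\end{equation*}
\end{definition}

\begin{lemma}
\label{rho}
We have $\rho(W)\le\dim W$.
If $Z$ is a smooth projective rationally connected complex variety, then $\rho(W\times Z)=\rho(W)$.
In particular, $\rho$ is a stable birational invariant, and a variety with $\rho(W)=\dim W$ is not ruled.
\end{lemma}

\begin{proof}
The inequality is clear.
We have $R(W\times Z)=R(W)$ and $(W\times Z)_\eta=W_\eta\times Z$.
The latter is equivalent to $W_\eta$ because $Z$ has a complex point.
\end{proof}

\section{Quadrics of first Witt index one}

Let $q$ be a nondegenerate quadratic form of dimension at least $3$ over a field $F$.
Let $Q$ be its projective quadric.

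\begin{definition}
We say that $q$, or $Q$, is \textbf{minimal} if $q$ is anisotropic over $F$ and has no two-dimensional totally isotropic subspace over $F(Q)$.
The second condition says that the first Witt index of $q$ is $1$.
\end{definition}

\begin{lemma}
\label{valuation-criterion}
Let $w:F^\times\twoheadrightarrow\Gamma$ be a valuation with residue characteristic zero.
Let $(q_{ij})$ be the Gram matrix of $q$ in some basis.
Suppose that
\begin{enumerate}
\item $q_{ii}\ne0$ for all $i$, and $2w(q_{ij})>w(q_{ii})+w(q_{jj})$ for $i\ne j$;
\item the values $w(q_{ii})$ are pairwise distinct in $\Gamma/2\Gamma$; and
\item some homomorphism $\chi:\Gamma\to\Z/2$ is nonzero on exactly one of them.
\end{enumerate}
Then $q$ is minimal.
\end{lemma}

\begin{proof}
A step of the Gram--Schmidt process subtracts $q_{1i}q_{1j}/q_{11}$ from $q_{ij}$ for $i,j\ne1$.
This preserves (1) and the values $w(q_{ii})$.
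In particular, (1) already implies nondegeneracy.
So we may assume that $q=\langle a_0,\dots,a_s\rangle$ is diagonal, with $\chi(w(a_0))\ne0$.
By (2), the nonzero terms of a sum $\sum a_iu_i^2$ have distinct values. Hence $q$ is anisotropic.

Let $u_1,\dots,u_s$ be indeterminates.
Give $F(u_1,\dots,u_s)$ the Gauss extension of $w$, whose value group is again $\Gamma$.
The value $\gamma$ of $h:=-a_0^{-1}\sum_{i\ge1}a_iu_i^2$ satisfies $\chi(\gamma)\ne0$.
The field $L:=F(u_1,\dots,u_s)(\sqrt h)$ contains $F(Q)$, and has a valuation with value group $\Gamma'=\Gamma+\Z\frac\gamma2$.
For distinct $i,j\ge1$, the difference $w(a_i)-w(a_j)$ lies in $\ker\chi$ but not in $2\Gamma$.
So it does not lie in $2\Gamma'=2\Gamma\cup(\gamma+2\Gamma)$.
Therefore $\langle a_1,\dots,a_s\rangle$ is anisotropic over $L$.
A totally isotropic plane for $q$ would meet the hyperplane $u_0=0$ nontrivially, so there is none.
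\end{proof}

A smooth projective variety $V$ over $F$ is \textbf{$2$-incompressible} if no closed subvariety $Z\subsetneq V$ acquires a closed point of odd degree over $F(V)$.
Such a variety is incompressible.
We use two results from the literature.

\begin{theorem}[Karpenko--Merkurjev {\cite[Theorem 3.1]{KM}}]
\label{KM}
A minimal quadric is $2$-incompressible.
\end{theorem}

\begin{theorem}[Karpenko \cite{Karpenko}]
\label{Karpenko}
Let $V$ and $W$ be projective homogeneous varieties under semisimple groups over $F$.
If $V_{F(W)}$ and $W_{F(V)}$ are $2$-incompressible, then so is $V\times W$.
\end{theorem}

Let $B$ be a complex variety.
Let $E\dashrightarrow B$ be a dominant rational map whose generic fiber is birational to a minimal quadric $Q$ over $\CC(B)$.

\begin{proposition}
\label{products}
Let $T$ be a complex variety and let $k\ge1$.
Let $Q_i$ be the pullback of $Q$ to $\CC(B^k\times T)$ along the $i$th projection.
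Then $Q_1\times\dots\times Q_k$ is $2$-incompressible.
\end{proposition}

\begin{proof}
An isotropic vector over $\CC(B\times T)$, or a totally isotropic plane over $\CC(E\times T)$, can be restricted to a general complex point of $T$.
So $Q$ remains minimal over $\CC(B\times T)$, and Theorem \ref{KM} gives the case $k=1$.

For $k>1$, put $V=Q_1$ and $W=Q_2\times\dots\times Q_k$.
The function field of $W$ is $\CC(B\times E^{k-1}\times T)$, and that of $V$ is $\CC(E\times B^{k-1}\times T)$.
By induction, with $T$ replaced by $E^{k-1}\times T$ and by $E\times T$ respectively, the hypotheses of Theorem \ref{Karpenko} hold.
\end{proof}

\section{Symmetric powers of Calabi--Yau manifolds}

In this paper, a \textbf{Calabi--Yau manifold} is a smooth projective complex variety $B$ of even dimension $b\ge2$, with trivial canonical bundle and $H^0(B,\Omega_B^i)=0$ for $0<i<b$.

Let $k_1,\dots,k_m$ be positive integers.
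For a quasi-projective variety $V$ and a subset $I\subseteq\{1,\dots,m\}$, write
\begin{equation*}
V^{(I)}:=\prod_{i\in I}\Sym^{k_i}V,\qquad k_I:=\sum_{i\in I}k_i.
\end{equation*}
When $I=\{1,\dots,m\}$, we write $V^{(*)}$ and $k_*$.

\begin{proposition}
\label{base}
Let $B$ be a Calabi--Yau manifold.
Then $B^{(*)}$ is not uniruled.
Suppose given a birational map from $B^{(*)}$ to a product $R_1\times\dots\times R_r$ of smooth projective varieties.
Then there is a decomposition $\{1,\dots,m\}=I_1\sqcup\dots\sqcup I_r$ such that $\CC(R_j)=\CC(B^{(I_j)})$ as subfields of $\CC(B^{(*)})$.
\end{proposition}

\begin{proof}
The holomorphic forms on a resolution of $B^{(*)}$ are the invariant holomorphic forms on $B^{k_*}$; see \cite[Section 1]{Steenbrink}.
Fix a volume form on $B$, and let $\omega_\alpha$ be its pullback from the $\alpha$th factor of $B^{k_*}$.
The $\omega_\alpha$ commute because $b$ is even.
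Let $\eta_i$ be the sum of the $\omega_\alpha$ over the $i$th block of factors.
Nonzero invariant forms occur only in degrees divisible by $b$, and $\eta_1,\dots,\eta_m$ are a basis of those of degree $b$.
Moreover,
\begin{equation}
\label{top-power}
\Big(\sum_i c_i\eta_i\Big)^{k_*}=k_*!\;\prod_i c_i^{k_i}\cdot\prod_\alpha\omega_\alpha.
\end{equation}
In particular there is a nonzero top form, so $B^{(*)}$ is not uniruled.

By the K\"unneth formula, each $R_j$ has a nonzero top form, and has no nonzero forms in degrees not divisible by $b$.
Hence $\dim R_j=N_jb$ for some integer $N_j$.
Also, the space of $b$-forms is the direct sum of the spaces $H_j:=H^0(R_j,\Omega^b)$.

If $\theta=\sum\theta_j$ with $\theta_j\in H_j$, then $\theta^{k_*}$ is a positive multiple of $\prod\theta_j^{N_j}$.
By \eqref{top-power}, the monomial $\prod c_i^{k_i}$ is therefore a product $\prod P_j(\theta_j)$, where $P_j$ is a homogeneous polynomial of degree $N_j$ on $H_j$.
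By unique factorization, each linear form $c_i$ depends on only one of the $\theta_j$.
Let $I_j$ be the set of $i$ for which $c_i$ depends on $\theta_j$.
Then $k_{I_j}=N_j$.
Since the $c_i$ are a basis of the dual space, $H_j$ is spanned by the $\eta_i$ with $i\in I_j$.

It follows that the nonzero form $\Theta_j:=\prod_{i\in I_j}\eta_i^{k_i}$ is pulled back both from a top form on $R_j$ and from a top form on $B^{(I_j)}$.
A rational function $f$ satisfies $df\wedge\Theta_j=0$ if, and only if, it is algebraic over $\CC(R_j)$, and likewise for $\CC(B^{(I_j)})$.
Both subfields are algebraically closed in $\CC(B^{(*)})$, so they are equal.
\end{proof}

\section{Symmetric powers of quadric bundles}

We keep the notation of the previous section.

\begin{definition}
A complex variety $E$ is a \textbf{good quadric bundle} if there is a dominant rational map $E\dashrightarrow B$ to a Calabi--Yau manifold whose generic fiber is birational to a minimal quadric.
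\end{definition}

Let $E$ be a quasi-projective good quadric bundle of dimension $n$.

\begin{proposition}
\label{rho-sym}
The map $E^{(I)}\dashrightarrow B^{(I)}$ is the maximal rationally connected fibration, and $\rho(E^{(I)})=nk_I$.
\end{proposition}

\begin{proof}
The base is not uniruled, by Proposition \ref{base}.
Over the finite extension $\CC(B^{k_I})$ of its function field, the generic fiber is birational to a product of quadrics.
That product is incompressible by Proposition \ref{products}.
So the generic fiber is incompressible.
\end{proof}

\begin{proposition}
\label{factor-E}
Let $W_1,\dots,W_r$ be complex varieties.
Let $Z$ and $Z'$ be smooth projective rationally connected complex varieties.
Suppose that $E^{(*)}\times Z$ is stably birational to $W_1\times\dots\times W_r\times Z'$.
Then there is a decomposition $\{1,\dots,m\}=I_1\sqcup\dots\sqcup I_r$ such that $\rho(W_j)=nk_{I_j}$ for all $j$.
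\end{proposition}

\begin{proof}
After multiplying $Z$ and $Z'$ by projective spaces, we have a birational map
\begin{equation*}
\varphi:E^{(*)}\times Z\dashrightarrow W_1\times\dots\times W_r\times Z'.
\end{equation*}
It induces a birational map $B^{(*)}\dashrightarrow\prod R(W_j)$.
Proposition \ref{base} provides subsets $I_j$ and identifies $R(W_j)$ birationally with $B^{(I_j)}$, in such a way that $\varphi$ is a map over $B^{(I_j)}$.

The source of $\varphi$ is the product of $E^{(I_j)}$ with another variety.
Fix a general complex point of that other variety, apply $\varphi$, and project to $W_j$.
This gives a rational map $E^{(I_j)}\dashrightarrow W_j$ over $B^{(I_j)}$.
In the same way, $\varphi^{-1}$ gives a rational map $W_j\dashrightarrow E^{(I_j)}$ over $B^{(I_j)}$.
So the two generic fibers are equivalent.
Lemma \ref{equivalent} and Proposition \ref{rho-sym} give $\rho(W_j)=\rho(E^{(I_j)})=nk_{I_j}$.
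\end{proof}

\chapter{Hypersurfaces double along a Calabi--Yau manifold}

Let $K:=\bigcup_{e\ge1}\CC((t^{1/e}))$ be the field of Puiseux series.
It is algebraically closed, and abstractly isomorphic to $\CC$.

\begin{definition}
A variety $X$ over $K$ \textbf{degenerates} to a complex variety $E$ if there is a smooth quasi-projective $\CC[[t]]$-scheme whose special fiber is birational to $E$, and whose base change to $K$ is birational to $X$.
\end{definition}

The goal of this chapter is Proposition \ref{degeneration}, which makes very general admissible complete intersections degenerate to good quadric bundles.

\section{Triangular systems of equations}

Because $\CC\cong K$, there is a valuation $v:\CC^\times\twoheadrightarrow\Q$ whose residue field $\kappa$ has characteristic zero.
Fix such a valuation, and fix $\epsilon\in\CC$ with $v(\epsilon)=1$.
The number $\epsilon$ is transcendental.
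This valuation only serves to verify Lemma \ref{valuation-criterion}, and has nothing to do with the parameter $t$.

\begin{construction}
\label{valuation}
Let $S$ be a projective space or a product of two projective spaces, and let $\A\subseteq S$ be a standard affine chart.
Let $g_1^0,\dots,g_s^0$ be sections of ample line bundles on $S$, defined over $\Q$.
Suppose that on $\A$ they have the form
\begin{equation*}
g_h^0=\xi'_h-(\text{a polynomial in }\xi_1,\dots,\xi_b),
\end{equation*}
where $\xi_1,\dots,\xi_b,\xi'_1,\dots,\xi'_s$ are the coordinates of $\A$ and $b\ge2$.

Choose sections $g_h^1$ of the same line bundles, defined over $\Q$, that cut out a smooth complete intersection.
Put $g_h:=g_h^0+\epsilon g_h^1$ and
\begin{equation*}
B:=\{g_1=\dots=g_s=0\}\subseteq S_\CC.
\end{equation*}
As $\epsilon$ is transcendental, $B$ is smooth of dimension $b$.
By the Lefschetz theorem it is connected and has no holomorphic $i$-forms for $0<i<b$.

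Over the valuation ring of $v$, the equations $g_h$ define a subscheme of $\A$ that is smooth along its special fiber. That fiber is an affine space with coordinates $\xi_1,\dots,\xi_b$.
The local ring at its generic point is thus a valuation ring of $\CC(B)$, with value group $\Q$ and residue field $\kappa(\xi_1,\dots,\xi_b)$.
Compose this valuation with the lexicographic monomial valuation of the residue field.
We obtain a valuation
\begin{equation*}
w:\CC(B)^\times\twoheadrightarrow\Gamma:=\Q\times\Z^b,
\end{equation*}
where $\Gamma$ is ordered lexicographically, $w(\epsilon)=(1,0)$, and the $w(\xi_i)$ are the standard basis of $\Z^b$.
The \textbf{parity} of a function is the image of its value in $\Gamma/2\Gamma=(\Z/2)^b$.
\end{construction}

Let $B$ and $w$ be as in Construction \ref{valuation}.
Suppose that $B$ is embedded in $\P^{n+1}$ over $\Q(\epsilon)$, with codimension $\ell\ge2$.
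Let $x_0$ be a homogeneous coordinate that does not vanish identically on $B$.
We regard forms as functions by setting $x_0=1$.

\begin{definition}
\label{triangular}
A \textbf{triangular system} of degree $d$ for $B$ consists of forms $A_p,A'_p$ vanishing on $B$, for $1\le p\le\ell$, and a form $G_0$, all with coefficients in $\Q(\epsilon)$, such that $\deg A_p+\deg A'_p=\deg G_0=d$ and the following hold.
\begin{enumerate}
\item The $dA_p$ are a basis of the conormal space of $B$ at its generic point.
\item In that space, $dA'_p\equiv m_p\,dA_p$ modulo $dA_1,\dots,dA_{p-1}$, for some $m_p\in\CC(B)^\times$.
\item The function $G_0|_B$ is nonzero, and the parities of $m_1,\dots,m_\ell,G_0|_B$ are pairwise distinct. Some coordinate of $(\Z/2)^b$ is nonzero on exactly one of them.
\end{enumerate}
\end{definition}

\section{Quintics and quartics}

\begin{proposition}
\label{quintics}
If $n\ge8$, some Calabi--Yau manifold $B\subseteq\P^{n+1}$ has a triangular system of degree $5$.
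\end{proposition}

\begin{proof}
Write $n=2b+e$, where $b\ge4$ is even and $0\le e\le3$.
Take coordinates $x_0,\dots,x_{2b+1},z_1,\dots,z_e$ on $\P^{n+1}$, and let $S=\P^{2b+1}$ be the subspace where the $z_l$ vanish.
Apply Construction \ref{valuation} to the quadrics $g_h^0=x_0x_{b+h}$, for $1\le h\le b+1$, with $\xi_i=x_i$.
Then $B$ has dimension $b$ and trivial canonical bundle.

As pairs $(A_p,A_p')$, take first $(g_h,\,x_{h-1}g_h)$ for $1\le h\le b+1$. Then take the first $e$ of the pairs
\begin{equation*}
(z_1,\,x_0x_1x_2z_1),\qquad(z_2,\,x_0x_1x_3z_2),\qquad(z_3,\,x_0x_2x_3z_3).
\end{equation*}
Put $G_0=x_0^2x_1x_2x_3$.
The functions $m_p$ and $G_0$ are distinct squarefree monomials in $x_1,\dots,x_b$.
Since $b\ge4$, exactly one of them involves $x_b$.
\end{proof}

\begin{proposition}
\label{quartics}
If $n\ge70$, some Calabi--Yau manifold $B\subseteq\P^{n+1}$ has a triangular system of degree $4$.
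\end{proposition}

\begin{proof}
Let $s\ge6$ be the integer with $2s^2\le n+2<2(s+1)^2$, and put $e=n+2-2s^2$.
Take coordinates $Z_{ij}$ and $z_l$ on $\P^{n+1}$, where $0\le i\le2s-1$, $0\le j\le s-1$ and $1\le l\le e$.
Embed $S=\P^{2s-1}\times\P^{s-1}$ by $Z_{ij}=x_iy_j$ and $z_l=0$.
We work in the chart $Z_{00}=1$, with $x_0=y_0=1$, and extend the other coordinates of $S$ to this chart by $x_i=Z_{i0}$ and $y_j=Z_{0j}$.

Since $\binom{s-2}2\ge s$, we may choose $s$ distinct two-element subsets $\{\alpha_h,\beta_h\}$ of $\{1,\dots,s-2\}$.
Apply Construction \ref{valuation} to the forms
\begin{equation*}
g_h^0=y_0\,(x_0x_{s-1+h}-x_{\alpha_h}x_{\beta_h}),\qquad1\le h\le s,
\end{equation*}
which have bidegree $(2,1)$.
The coordinates $\xi$ are $x_1,\dots,x_{s-1},y_1,\dots,y_{s-1}$.
Then $B$ has dimension $2s-2$ and trivial canonical bundle.
On $B$, the function $x_{s-1+h}$ has the parity of $x_{\alpha_h}x_{\beta_h}$.
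So $x_0,\dots,x_{2s-1}$ have distinct parities.
We list three groups of pairs $(A_p,A_p')$, in order.

(a) For $i,j\ge1$, in lexicographic order, take
\begin{equation*}
A=Z_{00}Z_{ij}-Z_{i0}Z_{0j},\qquad A'=Z_{i-1,j-1}Z_{ij}-Z_{i,j-1}Z_{i-1,j}.
\end{equation*}
Put $\nu_{ij}=Z_{ij}-x_iy_j$, which is zero if $i$ or $j$ is zero.
Along $S$ we have $dA=d\nu_{ij}$ and
\begin{equation*}
dA'=x_{i-1}y_{j-1}\,d\nu_{ij}+x_iy_j\,d\nu_{i-1,j-1}-x_{i-1}y_j\,d\nu_{i,j-1}-x_iy_{j-1}\,d\nu_{i-1,j}.
\end{equation*}
So $m=x_{i-1}y_{j-1}$.

(b) For $1\le h\le s$, let $A$ and $A'$ be quadrics in the $Z_{ij}$ that restrict on $S$ to $y_{\alpha_h}g_h$ and $y_{\beta_h}g_h$.
The function $y_{\alpha_h}A'-y_{\beta_h}A$ lies in the ideal generated by the $\nu_{ij}$.
So $m=y_{\beta_h}/y_{\alpha_h}$.

The parities obtained so far are distinct.
They belong to the set $\mathscr T$ of parities of the monomials $x_ix_{i'}y_jy_{j'}$ with $0\le i,i'\le s-1$ and $0\le j,j'\le s-2$.
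We have
\begin{equation*}
|\mathscr T|=\Big(1+\binom s2\Big)\Big(1+\binom{s-1}2\Big)\ge11\Big(1+\binom s2\Big)\ge2s^2+2s+2,
\end{equation*}
whereas the codimension of $B$ is $\ell=n+3-2s\le2s^2+2s+2$.

(c) For $1\le l\le e$, take $A=Z_{ij}z_l$ and $A'=Z_{i'j'}z_l$, so that $m=x_{i'}y_{j'}/(x_iy_j)$.
As $|\mathscr T|\ge\ell$, the indices can be chosen so that each new parity lies in $\mathscr T$ and has not been used before.

The differentials $dA$ in groups (a) and (c) are a basis of the conormal space of $S$.
Those in group (b) complete them to a basis of the conormal space of $B$.
Finally, put $G_0=Z_{00}^3Z_{0,s-1}$, which restricts to $y_{s-1}$.
No element of $\mathscr T$ involves $y_{s-1}$, so condition (3) holds.
\end{proof}

\section{The degeneration}

\begin{proposition}
\label{degeneration}
Let $n$ and $(d_1,\dots,d_c)$ be the dimension and multi-degree of an admissible complete intersection.
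Then there is a complete intersection over $K$ of this dimension and multi-degree, with coefficients in $\CC[t]$ that are algebraically independent over $\Q$, which degenerates to a good quadric bundle.
\end{proposition}

\begin{proof}
Suppose that $d_1$ is the largest degree.
By Propositions \ref{quintics} and \ref{quartics}, some Calabi--Yau manifold $B\subseteq\P^{n+1}$ has a triangular system of degree at most $d_1$.
Multiplying the $A_p'$ and $G_0$ by a power of the chart coordinate $x_0$, we may assume that its degree is $d_1$.
Regard $\P^{n+1}$ as the subspace of $\P^{n+c}$ where further coordinates $T_2,\dots,T_c$ vanish.

\emph{The family.}
Choose complex forms $G',G_2,\dots,G_c$ on $\P^{n+c}$, of degrees $d_1,d_2,\dots,d_c$, whose coefficients are algebraically independent over $\Q(\epsilon)$.
For a positive integer $M$, put
\begin{equation*}
F:=\sum_{p=1}^\ell\epsilon^{Mp}A_pA'_p,\qquad G:=G_0+\epsilon^MG'.
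\end{equation*}
Let $X\subseteq\P^{n+c}_K$ be defined by
\begin{equation}
\label{family}
F=t^2G,\qquad x_0^{d_j-1}T_j=tG_j\quad(2\le j\le c).
\end{equation}
The coefficients of these equations are algebraically independent over $\Q(\epsilon,t)$.
In particular, $X$ is a smooth complete intersection.

\emph{The quadric.}
By Definition \ref{triangular} (1), there is an affine open subset $U'$ of the chart $x_0=1$ in $\P^{n+1}$ that meets $B$, on which the $A_p$ generate the ideal of $B$ and define a smooth morphism to $\A^\ell$.
On $U'$, write $A'_p=\sum_{p'}c_{pp'}A_{p'}$.
By Definition \ref{triangular} (2), on $B$ we have $c_{pp}=m_p$ and $c_{pp'}=0$ for $p'>p$.
Consider the quadratic form
\begin{equation*}
q:=\sum_{p=1}^\ell\epsilon^{Mp}\Big(m_pu_p^2+\sum_{p'<p}c_{pp'}u_pu_{p'}\Big)-Gu_0^2
\end{equation*}
over $\CC(B)$.

For $1\le p'<p$ with $c_{pp'}|_B\neq0$, the element $2w(q_{pp'})-w(q_{pp})-w(q_{p'p'})$ of $\Q\times\Z^b$ has first coordinate $M(p-p')$ plus a constant independent of $M$.
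Choose $M$ so large that all these elements are positive and $w(G|_B)=w(G_0|_B)$.
Then condition (1) of Lemma \ref{valuation-criterion} holds.
Conditions (2) and (3) hold by Definition \ref{triangular} (3), because constants have trivial parity.
So $q$ is minimal.

\emph{The model.}
Shrink $U'$ so that $G$ has no zeros on $B\cap U'$, and put $U=U'\times\A^{c-1}\subseteq\P^{n+c}$.
Let $\mathscr U$ be the $\CC[[t]]$-scheme obtained from $U$ by adjoining coordinates $u_1,\dots,u_\ell,\tau_2,\dots,\tau_c$ subject to
\begin{equation*}
A_p=tu_p,\qquad T_j=t\tau_j.
\end{equation*}
It is a base change of the smooth morphism $(A_p,T_j):U\to\A^{\ell+c-1}$, so it is smooth over $\CC[[t]]$.
Its generic fiber is $U_{\CC((t))}$, and its special fiber is $(B\cap U')\times\A^{\ell+c-1}$.

Divide the equations \eqref{family} by $t^2$ and by $t$ respectively.
We obtain the subscheme $\mathscr V\subseteq\mathscr U$ given by
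\begin{equation*}
\sum_{p,p'}\epsilon^{Mp}c_{pp'}u_pu_{p'}=G,\qquad\tau_j=G_j.
\end{equation*}
The base change of $\mathscr V$ to $K$ is $X\cap U_K$.
Its special fiber $E$ is isomorphic to the hypersurface $q(1,u_1,\dots,u_\ell)=0$ in $(B\cap U')\times\A^\ell$.
As $G$ is invertible there, $E$ is smooth over $B\cap U'$, and has codimension $c$ in the special fiber of $\mathscr U$.
It is irreducible because its generic fiber over $B$ is.
Thus $\mathscr V$ is smooth over $\CC[[t]]$, and $X$ degenerates to the good quadric bundle $E$.
\end{proof}

\chapter{Indecomposability}

\section{A necessary condition for stable birationality to a product}

Let $\SB_K$ and $\SB_\CC$ denote the monoids of stable birational classes over $K$ and over $\CC$.

\begin{theorem}[Nicaise--Shinder {\cite[Section 3]{NS}}; see also \cite{NO}]
\label{volume}
There is a ring homomorphism $\Vol:\Z[\SB_K]\to\Z[\SB_\CC]$ with the following property.
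Let $\mathscr Y$ be a regular, flat, projective scheme over $\CC[[t^{1/e}]]$, with geometrically integral generic fiber, whose special fiber is a reduced divisor $\sum D_i$ with strict normal crossings.
Then
\begin{equation*}
\Vol[\mathscr Y_K]=\sum_{J\ne\varnothing}(-1)^{|J|-1}\Big[\bigcap_{i\in J}D_i\Big],
\end{equation*}
where the class of an intersection is the sum of the classes of its components.
\end{theorem}

\begin{remark}
\label{shape}
By resolution and semistable reduction \cite{KKMS}, every variety $Y$ over $K$ is birational to such a $\mathscr Y_K$.
So $\Vol[Y]$ is a sum of classes of varieties of dimension $\dim Y$, all with positive sign, plus an integer combination of classes of varieties of smaller dimension.
If $Z$ is a complex variety, then $\Vol[Z_K]=[Z]$.
\end{remark}

\begin{lemma}
\label{no-cancellation}
Let $V$ be a variety over $K$ that degenerates to a complex variety $W$ with $\rho(W)=\dim W$.
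Let $Z$ be a smooth projective rationally connected complex variety.
Then $[W\times Z]$ has positive coefficient in $\Vol[V\times Z_K]$.
\end{lemma}

\begin{proof}
Let $\mathscr V$ be a smooth scheme exhibiting the degeneration.
For a suitable $e$, its base change to $\CC[[t^{1/e}]]$ is birational to a scheme $\mathscr Y$ as in Theorem \ref{volume}.
This base change is still smooth, with the same special fiber.
So $W$ is birational to a divisor on a normal scheme that is proper and birational over $\mathscr Y$.

By Abhyankar's lemma, an exceptional divisor over a regular excellent scheme is ruled \cite[Theorem VI.1.2]{Kollar1996}.
By Lemma \ref{rho}, $W$ is not ruled.
Hence $W$ is birational to one of the components $D_i$.

Now multiply the formula for $\Vol[V]$ by $[Z]$.
The class $[W\times Z]$ occurs with positive sign.
Each term with negative sign is of the form $[D\times Z]$ with $\dim D<\dim W$.
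For such a term, Lemma \ref{rho} gives
\begin{equation*}
\rho(D\times Z)\le\dim D<\dim W=\rho(W\times Z).
\end{equation*}
So none of these terms equals $[W\times Z]$.
\end{proof}

\begin{theorem}
\label{criterion}
Let $X$ be a projective variety of dimension $n$ over $K$ that degenerates to a good quadric bundle.
Let $k_1,\dots,k_m$ be positive integers.
Let $Y_1,\dots,Y_r$ be varieties over $K$.
Let $Z$ and $Z'$ be smooth projective rationally connected complex varieties.
Suppose that
\begin{equation*}
X^{(*)}\times Z_K\qquad\text{and}\qquad Y_1\times\dots\times Y_r\times Z'_K
\end{equation*}
are stably birational.
Then there is a decomposition $\{1,\dots,m\}=I_1\sqcup\dots\sqcup I_r$ such that $\dim Y_j\ge nk_{I_j}$ for all $j$.
\end{theorem}

\begin{proof}
Let $\mathscr V$ exhibit the degeneration, and let $E$ be its special fiber.
In the $k$th fiber power of $\mathscr V$ over $\CC[[t]]$, consider the open subscheme of tuples of distinct points.
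The symmetric group acts freely on it, so the quotient is smooth over $\CC[[t]]$.
Taking products of these quotients, we see that $X^{(*)}$ degenerates to $E^{(*)}$.

By Proposition \ref{rho-sym} and Lemma \ref{no-cancellation}, the class $[E^{(*)}\times Z]$ has nonzero coefficient in
\begin{equation*}
\Vol[X^{(*)}\times Z_K]=\Vol[Y_1]\dotsm\Vol[Y_r]\cdot[Z'].
\end{equation*}
Expand the right-hand side using Remark \ref{shape}.
We find complex varieties $W_j$ with $\dim W_j\le\dim Y_j$ such that $E^{(*)}\times Z$ is stably birational to $W_1\times\dots\times W_r\times Z'$.
Proposition \ref{factor-E} then gives subsets $I_j$ with
\begin{equation*}
nk_{I_j}=\rho(W_j)\le\dim W_j\le\dim Y_j.\qedhere
\end{equation*}
\end{proof}

\section{Indecomposable complete intersections}

\begin{remark}
\label{transport}
The fields $\CC$ and $K$ are algebraically closed, and have the same transcendence degree over $\Q$.
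Given a finite family in $\CC$ and one of the same length in $K$, each algebraically independent over $\Q$, there is therefore an isomorphism $\CC\to K$ taking the first to the second.
Base change along it preserves dimensions, products, symmetric powers and stable birational equivalence.
\end{remark}

\begin{theorem}
\label{Main}
Let $X$ be a very general admissible complete intersection of dimension $n$.
Let $k_1,\dots,k_m$ be positive integers, and let $Y_1,\dots,Y_r$ be complex varieties.
Suppose that $\prod_i\Sym^{k_i}X$ and $\prod_jY_j$ are stably birational.
Then there is a decomposition $\{1,\dots,m\}=I_1\sqcup\dots\sqcup I_r$ such that $\dim Y_j\ge n\sum_{i\in I_j}k_i$ for all $j$.
\end{theorem}

\begin{proof}
By Remark \ref{transport}, some isomorphism $\CC\to K$ takes $X$ to the complete intersection of Proposition \ref{degeneration}.
Apply Theorem \ref{criterion} with $Z$ and $Z'$ equal to a point.
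\end{proof}

\begin{theorem}
\label{Free}
Let $X_1,\dots,X_s$ be admissible Fano complete intersections whose coefficients are jointly algebraically independent over $\Q$.
Then the classes of the varieties $\Sym^kX_a$, for $k\ge1$ and $1\le a\le s$, freely generate a commutative submonoid of $\SB_\CC$.
\end{theorem}

\begin{proof}
Suppose that two products of such varieties are stably birational.
Let $\Sym^{k_1}X_1,\dots,\Sym^{k_m}X_1$ be the factors of the first product that involve $X_1$, and let $\Sym^{l_1}X_1,\dots,\Sym^{l_r}X_1$ be those of the second.
By symmetry, it suffices to show that the lists $(k_i)$ and $(l_j)$ agree up to order.

By Remark \ref{transport}, some isomorphism $\CC\to K$ takes $X_1$ to the complete intersection of Proposition \ref{degeneration}, and takes the coefficients of $X_2,\dots,X_s$ into the subfield $\CC\subseteq K$.
Fano varieties are rationally connected \cite[Theorem V.2.13]{Kollar1996}.
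So the remaining factors of the two products become birational to $Z_K$ and $Z'_K$, for smooth projective rationally connected complex varieties $Z$ and $Z'$.

If one of the two lists is empty, Theorem \ref{criterion} applied with $Y_1$ a point shows that the other is empty too.
Otherwise, that theorem gives subsets $I_j$ with $l_j\ge k_{I_j}$, so $\sum l_j\ge\sum k_i$.
Exchanging the two products gives the opposite inequality.
Hence $l_j=k_{I_j}$ for all $j$, that is, $(k_i)$ refines $(l_j)$.
Likewise $(l_j)$ refines $(k_i)$, so the two lists agree up to order.
\end{proof}

\end{document}
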